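\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\MPC}{\textsf{MPC}}
\newcommand{\LOCAL}{\textsf{LOCAL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\site}{\operatorname{site}}

\title{\textbf{Nearly Logarithmic Lower Bounds for Set Cover and Dominating Set in Low-Space Massively Parallel Computation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Conditional lower bounds for local graph problems in low-space \emph{Massively Parallel Computation} (\MPC) are usually obtained by lifting from the \LOCAL{} model. Such bounds never exceed order $\log\log n$, and they apply only to component-stable algorithms. We prove an almost exponentially larger bound that does not use stability.

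We assume the connectivity conjecture, and that subexponentially secure pseudorandom functions exist in $\mathsf{NC}$. For all algorithms with local space $n^{1/60}$, polynomially many machines and polynomial-time local computation, we show:
\begin{itemize}
\item Approximating minimum set cover within any polylogarithmic factor requires $\log n/(\log\log n)^{O(1)}$ rounds.
\item The same holds for minimum dominating set, which has an $O(\log n)$-round \LOCAL{} algorithm. So this problem admits essentially no \MPC{} speed-up over \LOCAL.
\end{itemize}
The proof is a direct reduction. A single call to an approximation algorithm performs $\log n/(\log\log n)^{O(1)}$ consecutive steps of pointer doubling.
\end{abstract}

\section{Introduction}

This paper asks how hard a \emph{local} graph problem can be in the low-space \MPC{} model. We find that it can be almost as hard as connectivity. We show this for two of the most basic local problems, approximate set cover and approximate dominating set.

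\paragraph{Background.}
In \MPC{} \cite{KSV10}, the input is spread over polynomially many machines that compute and exchange messages in synchronous rounds. In the low-space regime each machine holds $O(n^\phi)$ words for a constant $\phi<1$. A superconstant lower bound for a problem in $\mathsf P$ would separate $\mathsf{NC}^1$ from $\mathsf P$ \cite{RVW18}, so the known bounds are conditional. The standard hypothesis is the \emph{connectivity conjecture}: telling one cycle from two takes $\Omega(\log n)$ rounds. It yields logarithmic bounds for many global problems \cite{NS22}.

For local problems, meaning those with polylogarithmic \LOCAL{} algorithms, the main tool is due to Ghaffari, Kuhn and Uitto \cite{GKU19}, and was revised and extended by Czumaj, Davies and Parter \cite{CDP21}. It turns a $T$-round \LOCAL{} lower bound into a conditional $\Omega(\log T)$-round \MPC{} lower bound. The tool has two limits.

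First, it applies only to \emph{component-stable} algorithms, whose output on one connected component may not depend on the others. Czumaj, Davies and Parter showed that unstable algorithms can be faster, and left hardness for such algorithms as their main open problem.

Second, it gives at most $\Omega(\log\log n)$ for a local problem, while the known algorithms are exponentially slower. Maximal independent set and matching take $\tilde O(\sqrt{\log n})$ rounds \cite{GU19}, and a logarithmic approximation of set cover takes $\tilde O(\log^{3/2}n)$ rounds \cite{DDLM24}. Cho, Dory, Maus and de Vos \cite{CDMV26} describe a sublogarithmic algorithm for set cover as a major open problem of the field.

\subsection{Our aims}

The two limits suggest two questions.

\begin{question}\label{q:unstable}
Can a local graph problem be proved conditionally hard for algorithms that are not component-stable?
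\end{question}

\begin{question}\label{q:large}
Does the connectivity conjecture force some local problem far above $\poly(\log\log n)$ rounds? In particular, can set cover be approximated in $\log^{1-\Omega(1)}n$ rounds?
\end{question}

\subsection{Our contributions}

We call an \MPC{} algorithm \emph{efficient} if its local computation takes polynomial time. For set cover, $n$ is the number of sets plus the number of elements. Our two hypotheses are stated in Section~\ref{sec:model}.

\begin{theorem}\label{thm:main}
Assume the connectivity conjecture and the existence of subexponentially secure pseudorandom functions in $\mathsf{NC}$. For every constant $c\ge1$ there is a constant $C$ such that no efficient \MPC{} algorithm with local space $O(n^{1/60})$ computes a $(\log^c n)$-approximate minimum set cover in
\[
 o\bigl(\log n/(\log\log n)^{C}\bigr)
\]
rounds.
\end{theorem}

\begin{corollary}\label{cor:ds}
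The same lower bound holds for minimum dominating set, minimum connected dominating set, and fractional set cover.
\end{corollary}

Nothing is assumed about stability, and the total space may be any polynomial. Dominating set has an $O(\log n)$-round \LOCAL{} algorithm with a logarithmic approximation ratio \cite{KMW06}. So, under our hypotheses, there is a local problem that answers Question~\ref{q:unstable} and the first part of Question~\ref{q:large} positively, and the algorithm sought in the second part does not exist. To our knowledge, no bound above $\Omega(\log\log n)$ was known for these problems, even for stable algorithms.

\paragraph{Scope.}
Theorem~\ref{thm:main} needs three things that the lifting theorem does not: a cryptographic assumption, efficient local computation, and a small space exponent. The last restriction still covers every \emph{scalable} algorithm, that is, one that works for each constant $\phi>0$. The theorem says nothing about maximal independent set or matching.

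\paragraph{Instances with a planted cover.}
An element of our instance is a \emph{token} together with one guess for each of $K$ levels. At every level the tokens are divided into groups, and each group has a secret low-degree polynomial. A token that has guessed correctly so far can compute one evaluation of this polynomial, and must guess its coefficients. One planted set per group covers all wrong guesses, and any other set covers few correct ones. Every good cover therefore reveals most secrets of the last level (Section~\ref{sec:instances}).

\paragraph{Hiding a computation in the secrets.}
We change the secrets in a way that depends on the input, yet leaves the public instance independent of the input except at its first level. The changed secrets are computationally indistinguishable from fresh ones. So even an unstable algorithm cannot single out the last-level secret that holds our answer. Within $\poly(\log\log n)$ levels, the changes can evaluate any shallow circuit (Section~\ref{sec:circuits}).

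\paragraph{Following unknown pointers.}
The main difficulty is to move a value along a pointer that the reduction cannot compute. Changing the secret of one token requires changing the rest of its group, and all members of a group must look alike. With only polynomially many sets, the members cannot be located independently of each other.

We let their locations be overlapping halves of one string. If the receiver's location has $t$ bits unknown to the reduction, then each other member's location has only about $t/2$. After $O(\log\log n)$ levels, few enough unknown bits remain to try all their values. Pseudorandom functions let a shallow circuit compute the secrets stored at the unknown locations (Section~\ref{sec:transport}).

\paragraph{Earlier ideas.}
Chakrabarti and Wirth \cite{CW16} used nested low-degree varieties to embed one chain of pointers in set cover, proving a streaming lower bound. Assadi and Khanna \cite{AK18} proved round lower bounds for maximum coverage in a coordinator model. Both rest on communication complexity and do not apply to general \MPC{} algorithms. Chung, Ho and Sun \cite{CHS20} used a random oracle to build a function that is hard for \MPC.

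Hiding a solution among locally indistinguishable alternatives goes back to Kuhn, Moscibroda and Wattenhofer \cite{KMW06}. Our groups hold Shamir shares \cite{Sha79}, our multiplication step is Beaver's \cite{Bea91}, and the overlapping halves form a design in the spirit of Nisan and Wigderson \cite{NW94}.

\section{Model and Hypotheses}\label{sec:model}

Algorithms use $\poly(n)$ machines, may be randomized and non-uniform, and succeed with probability $1-o(1)$. An algorithm is efficient if each machine's computation in each round is a circuit of size $\poly(n)$. Sorting, aggregation, and making polynomially many copies of the input take $O(1)$ rounds \cite{GSZ11}. Logarithms are binary.

\begin{conjecture}[Connectivity conjecture]
For every constant $\phi<1$, no \MPC{} algorithm with local space $O(n^\phi)$ distinguishes one $n$-node cycle from two $\frac n2$-node cycles in $o(\log n)$ rounds.
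\end{conjecture}

\begin{assumption}[Pseudorandom functions]\label{ass:prf}
There is a constant $\varepsilon>0$ with the following property. For all large $\lambda$ there is a distribution over Boolean circuits $F:\{0,1\}^\lambda\to\{0,1\}$, of fan-in two and depth $(\log\lambda)^{O(1)}$, such that no oracle circuit of size $2^{\lambda^\varepsilon}$ distinguishes $F$ from a uniformly random function with advantage above $2^{-\lambda^\varepsilon}$.
\end{assumption}

This follows from subexponential hardness of decisional Diffie--Hellman \cite{NR04} or of learning with errors \cite{BPR12}.

We reduce from \emph{composition}. The input consists of permutations $\theta_1,\dots,\theta_{2^H}$ of $[N]$, where $N$ is a power of two. The task is to compute $\Theta=\theta_{2^H}\circ\dots\circ\theta_1$.

\begin{lemma}\label{lem:comp}
Let $H=H(N)\le\log N$ tend to infinity. If composition has a deterministic $o(H)$-round algorithm with local space $O(N^{11/12})$, then the connectivity conjecture is false.
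\end{lemma}

\begin{proof}
Let the input graph have $n$ nodes. Let $\theta$ map each directed edge to the next directed edge along its cycle, and pad with fixed points to a power of two $N=\Theta(n)$. The graph has two cycles exactly when $\theta^{n/2}$ is the identity. Writing $n/2$ in base $2^H$, we compute $\theta^{n/2}$ with $O(\log N/H)$ compositions of at most $2^H$ permutations each. This takes $o(\log n)$ rounds.
\end{proof}

A permutation has \emph{rank} $s$ if it is the product of an aligned interval of $2^s$ input permutations, or the inverse of such a product. For $s\ge1$, every permutation of rank $s$ equals $\psi_2\circ\psi_1$, where $\psi_1$, $\psi_1^{-1}$ and $\psi_2$ have rank $s-1$.

\section{Set Cover Instances with Planted Solutions}\label{sec:instances}

\subsection{Parameters, tokens and levels}

Let $N$ be large. A probability is \emph{negligible} if it is $N^{-\omega(1)}$. Let $d$ be the least power of two with $d\ge\log^{c+4}N$. Let $\F$ be the field with $d^{11}$ elements, which has characteristic two, and fix $Y\subseteq\F$ of size $d$. Put
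\[
 M=d^{10},\qquad w=27\log N,\qquad T=2\lceil\log w\rceil,\qquad B=T+1 .
\]
We use Assumption~\ref{ass:prf} with $\lambda=\lceil M^{2/\varepsilon}\rceil$. Let $\delta=(\log\log N)^{O(1)}$ be an integer that is at least $\log\log N$ and at least the depth of $F$. Put
\[
 D=\delta^3,\qquad H=\lfloor\log N/(\log\log N)^C\rfloor,\qquad K=H\bigl((D+1)(B+1)+T\bigr)+1 .
\]
We choose the constant $C$ so that $d^{40BK}\le N^{1/2}$. In particular, $K\le\log N$.

A \emph{slice} is a vector $y\in Y^K$. A \emph{position} is a pair $(p,\iota)$, where $p\in\{0,1\}^w$ is a \emph{place} and $\iota\in[M]$. A \emph{token} is a slice together with a position. The $M$ tokens with the same slice and place form a \emph{pool}.

There are $K$ \emph{levels}. Level $j$ has a \emph{degree} $\nu_j$, and at this level a token has a \emph{value} in $\F^{\nu_j}$. The level also has a \emph{link} $L_j$, which is a fixed $\F$-valued function of the values at earlier levels. The first level has link $0$.

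The levels form $H$ \emph{stages}, followed by one \emph{final} level of degree $0$. A stage consists of $D+1$ blocks and then $T$ transport levels.
\begin{itemize}
\item A \emph{block} starts with a \emph{merge} level of degree $2B$, whose value we write $(a_1,\dots,a_B,r_1,\dots,r_B)$. Then come $B$ \emph{split} levels of degree $1$. The $t$-th has link $a_t$ and value $b_t$. The \emph{outputs} of the block are $o_t=r_t+b_t$.
\item If another block follows in the same stage, its merge level has link $o_1+o_2+o_3o_4$.
\item The outputs of the last block form a vector $\sigma_0\in\F^B$. The $i$-th \emph{transport} level has degree $B-i$, and its link is the last coordinate of $\sigma_{i-1}$. The vector $\sigma_i\in\F^{B-i}$ is the sum of the other coordinates of $\sigma_{i-1}$ and the value at this level.
\item The level after the stage has link $\sigma_T\in\F$.
\end{itemize}

\subsection{Frames and plantings}

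The next lemma provides the overlapping halves.

\begin{lemma}\label{lem:design}
There are injections $f_{i,t}:[w]\to[2w]$, for $i\in[T]$ and $t\in Y$, with two properties.
\begin{enumerate}
\item[(a)] For $t\ne t'$, the images of $f_{i,t}$ and $f_{i,t'}$ share at most $2w/3$ points.
\item[(b)] Suppose $t_i\ne t_i'$ for all $i\in[T]$. Let $J_T=[w]$ and $J_{i-1}=f_{i,t_i}^{-1}(f_{i,t_i'}(J_i))$. Then $|J_0|\le5\log d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the injections independently and uniformly. Each of the polylogarithmically many pairs violates (a) with probability $e^{-\Omega(w)}$.

For (b), let $r=5\log d$. Any $r$ given points lie in the image of $f_{i,t_i}$ with probability at most $2^{-r}$. So $\mathbf E\binom{|J_{i-1}|}{r}\le2^{-r}\,\mathbf E\binom{|J_i|}{r}$, and $\Pr[|J_0|\ge r]\le w^r2^{-rT}\le d^{-5T/2}$. A union bound over the at most $d^{2T}$ sequences finishes the proof.
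\end{proof}

A \emph{line} of level $j$ is a set of $d$ slices that agree outside coordinate $j$. At a merge, split or final level, a \emph{frame} consists of the $d$ tokens of a line that have a given position.

If level $j$ is the $i$-th transport level of its stage, a frame is given by a line and a \emph{label} $x\in\{0,1\}^{2w}$. It consists of the $d$ pools $(y,\,x\circ f_{i,y_j})$, where $y$ ranges over the line. We say that the label \emph{passes through} these pools. Each pool has $2^w$ labels through it. By Lemma~\ref{lem:design}(a),
\begin{equation}\label{eq:spread}
 \text{at most a $2^{-w/3}=N^{-9}$ fraction of them pass through any other given pool.}
\end{equation}

A \emph{planting} specifies, at each level $j$, a family of disjoint \emph{groups}. Each group lies in a frame and has one token from each slice of its line. A token in no group is a \emph{stray} at this level. Each group and each stray has a polynomial over $\F$ of degree at most $\nu_j$.

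\begin{definition}[Natural planting]
Let $\bar m=(1-1/d)M$.
\begin{itemize}
\item At a merge, split or final level, every frame is a group.
\item At a transport level, every frame receives a Poisson number of groups with mean $\bar m2^{-w}$. Each pool assigns the groups through it to distinct uniformly random tokens. In the negligible event that some pool has too many groups, the level is left without groups.
\item All polynomials are uniformly random.
\item Lines of level $j$ that differ only in coordinates of earlier merge levels are \emph{copies}, and receive the same groups and polynomials. All other choices are independent.
\end{itemize}
\end{definition}

The number of groups through a pool is Poisson with mean $\bar m$. So, except with negligible probability, every pool has between $M/(2d)$ and $2M/d$ strays at each transport level.

\subsection{The instance}

For a polynomial $z$, let $z^+$ be the vector of its non-constant coefficients. Suppose that a token $\tau$ in slice $y$ has polynomial $z_j$ at level $j$. Its \emph{true value} at this level is $z_j^+$, its \emph{check} is $z_j(y_j)$, and its \emph{mask} is
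\[
 \mu_j(\tau)=z_j(y_j)+L_j(z_1^+,\dots,z_{j-1}^+).
\]
The instance $I(\mu)$ depends only on the masks. Its elements are the pairs $(\tau,g)$, where $\tau$ is a token and $g=(g_1,\dots,g_K)$ is a sequence of guesses with $g_j\in\F^{\nu_j}$. It has two kinds of sets.
\begin{itemize}
\item For each level $j$, frame $G$ of that level, and polynomial $z$ of degree at most $\nu_j$, there is a set $(G,z)$. It contains $(\tau,g)$ if $\tau\in G$, if
\[
 L_j(g_1,\dots,g_{j-1})+\mu_j(\tau)=z(y_j),
\]
and if $g_j\ne z^+$. At the final level the last condition is omitted, and these sets are called \emph{final}.
\item Each token has a \emph{private} set containing all its elements.
\end{itemize}
A set $(G,z)$ is \emph{planted} if some group in frame $G$ has polynomial $z$. By the choice of $C$, the instance has size $N\le n\le N^{55}$.

\begin{lemma}\label{lem:sound}
With probability $1-o(1)$ over the natural planting, every $(\log^cn)$-approximate cover of $I(\mu)$ contains a $1-o(1)$ fraction of the planted final sets, and only an $o(1)$ fraction of all final sets.
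\end{lemma}

\begin{proof}
Let $X$ be the number of tokens. The \emph{true element} of a token is the one whose guesses are its true values.

Suppose $\tau$ is never a stray. An element $(\tau,g)$ lies in a planted set at the first level where $g$ is wrong. If $g$ is never wrong, it lies in a planted final set. There are at most $KX/d$ planted sets, and at most $2KX/d$ tokens are ever strays. Adding the private sets of those tokens gives a cover of size at most $3KX/d$.

Next we show that each non-final set contains at most $\log^2N$ true elements. This is clear for private sets. If $(G,z)$ contains the true element of a token with polynomial $z'$, then $z\ne z'$ and $z(y_j)=z'(y_j)$. So each group or stray contributes at most $\nu_j\le2B$ true elements, which settles merge and split levels.

At a transport level, fix the groups. A group or stray contributes with probability at most $1/|\F|$ times the number of its tokens in $G$. These events are independent, and their probabilities sum to at most $dM/|\F|=1$. So at least $\log N$ of them occur with probability at most $1/(\log N)!$, which is negligible. A union bound over the sets proves the claim.

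An approximate cover has at most $3KX\log^cn/d$ sets. Its non-final sets thus contain only $o(X)$ true elements. If it omits a planted final set, then all $d$ true elements of that group must lie in non-final sets. This proves the first statement. The second holds because there are $|\F|X/d$ final sets.
\end{proof}

\section{Evaluating Circuits inside a Planting}\label{sec:circuits}

\subsection{Requests}

The reduction starts from a \emph{base planting} that does not depend on the input. It then changes this planting, working from the last level to the first.

We use independent pseudorandom functions $F_0,\dots,F_H$. \emph{Epoch} $e$ consists of the transport levels of stage $e$ (none if $e=0$) and the blocks of stage $e+1$ (the final level if $e=H$). A random object is \emph{drawn from} $F_e$ if its bits are read from $F_e$ at inputs that spell out which object it is. Such inputs need only $O(\log N)$ bits. The base polynomials of the merge, split and final levels are drawn from the function of their epoch, and copies share their polynomials.

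Fix a \emph{target} $\hat y\in Y^K$. A slice is \emph{on target before level $j$} if it agrees with $\hat y$ at all split and transport levels before $j$. A \emph{request} before level $j$ assigns an amount to each \emph{suffix} $(y_j,\dots,y_K)$ and each position. A quantity, such as a check, a link or an output, \emph{meets} the request if it changes by this amount in the slices that are on target before $j$, and does not change in the other slices.

If the check and the link of a level meet the same request, then the masks of that level do not change. A request does not depend on earlier merge coordinates, so our changes will keep copies identical.

\begin{definition}
A request is \emph{regular of rank $s$} if, for each suffix, it is either zero or of the following form. There are a permutation $\psi$ of rank $s$, a bit index $b$, and an index set $\cA$ with $|\cA|\le d^{6T(H-s)}$. The request equals
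\[
 \kappa(v,a)\cdot\psi(v)_b\quad\text{at position }\pos(v,a),\qquad v\in[N],\ a\in\cA,
\]
and is zero elsewhere. These positions have distinct places. The functions $\pos$ and $\kappa$, and the choice of $\psi$ and $b$ as formal expressions, do not depend on the input. Both functions are computed by circuits of depth $O(\delta^2)$, which may contain $F_s$ and $F_{s+1}$ but no other $F_e$.
\end{definition}

The constants hidden in $O(\delta^2)$ will not depend on $s$. Stage $s$ will meet a regular request of rank $s$ by passing a regular request of rank $s-1$ to the stage before it.

\subsection{Blocks}

\begin{lemma}\label{lem:block}
Let $\Delta_1,\dots,\Delta_B$ be requests on the outputs of a block. They can be met by changing the polynomials of the block, without changing the masks of its split levels. The checks of its merge level then meet a request that equals, for each suffix, a constant times one of the $\Delta_t$. The constant and $t$ depend only on the suffix.
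\end{lemma}

\begin{proof}
Fix a position and a suffix after the block, and consider slices that are on target before the block. Write $y_0$ for the merge coordinate and $y_1,\dots,y_B$ for the split coordinates, and let $\xi$ be the variable of the polynomials.

For each $t$, consider the group of split level $t$ whose other split coordinates agree with $\hat y$. Add $\Delta_t(\xi+\hat y_t)$ to its polynomial. The member with $y_t=\hat y_t$ keeps its check, and its output $o_t$ changes by $\Delta_t$.

For each other member, the check changes by $\Delta_t(y_t+\hat y_t)$ and $b_t$ changes by $\Delta_t$. To compensate, add
\[
 \Delta_t\bigl((y_t+\hat y_t)\,\xi^t+\xi^{B+t}\bigr)
\]
to that member's merge polynomial. Now $a_t$ changes by the same amount as the check, and $o_t=r_t+b_t$ is restored.

A merge polynomial is changed only in slices that differ from $\hat y$ in exactly one split coordinate $t$ of the block. There the merge check changes by $\Delta_t\bigl((y_t+\hat y_t)y_0^t+y_0^{B+t}\bigr)$, as required.
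\end{proof}

\subsection{Circuits}

\begin{lemma}\label{lem:circuit}
Consider a request on $\sigma_0$ in stage $s$. Suppose that, for each suffix, it is zero or has the following form.
\begin{itemize}
\item It is supported on positions $\site(u,a')$ with distinct places, where $u\in[N]$ and $a'$ ranges over at most $d^{6T(H-s+1)}$ indices. The function $\site$ has a circuit of depth $O(\delta)$ that uses $F_s$.
\item At $\site(u,a')$ it is computed from $u$, $a'$ and the values at $u$ of two permutations of rank $s-1$, by one circuit of depth $O(\delta^2)$ that uses $F_s$ and $F_{s+1}$.
\end{itemize}
Then the blocks of stage $s$ can meet the request. There is a regular request of rank $s-1$ such that, if the link of the first block meets it, all masks of the blocks change by amounts independent of the input. If $F_{s-1}$ is replaced by a random function, the changed blocks are distributed as in the natural planting, for any input and any fixed $F_s,\dots,F_H$.
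\end{lemma}

\begin{proof}
View the circuit as an arithmetic circuit over $\F$ with fan-in two. Its $B$ outputs have depth at most $D$. Call an input wire \emph{hard} if it carries a bit of one of the two permutations. The other input wires are \emph{easy}: they carry constants or bits of $(u,a')$.

We work backwards through the blocks. For each suffix, the current request will have the form $\kappa U$ on the sites, where $U$ is one wire and $\kappa$ is an input-independent function of the site. Lemma~\ref{lem:block} turns such requests on the outputs of a block into such a request on its merge checks. We pass a request $\kappa U$ through the link $o_1+o_2+o_3o_4$ of the preceding block as follows.
\begin{itemize}
\item If $U$ is easy, drop the request. The mask changes by $\kappa U$.
\item If $U$ is hard, request $\kappa U$ on $o_1$.
\item If $U=U_1+U_2$, request $\kappa U_1$ on $o_1$ and $\kappa U_2$ on $o_2$.
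\item If $U=U_1U_2$, let $\bar o_3,\bar o_4$ be the base outputs in the on-target slice. Request
\[
 \kappa\bar o_4U_1\text{ on }o_1,\qquad \bar o_3U_2\text{ on }o_2,\qquad \kappa U_1\text{ on }o_3,\qquad U_2\text{ on }o_4 .
\]
The cross terms cancel, so the link changes by $\kappa U_1U_2$.
\end{itemize}
After $D$ links only input wires remain. At the first block we again drop easy wires, and the hard wires form a request of rank $s-1$. Its coefficient is a product of $O(D)$ constants and base outputs at the site. It therefore has a circuit of depth $O(\delta^2)$ that uses $F_{s-1}$ and $F_s$, and the request is regular.

For the last statement, each changed polynomial is its own uniform base polynomial plus a correction. A correction in a block depends on base polynomials of later blocks, and possibly on the three polynomials that determine $\bar o_3$ and $\bar o_4$ in the on-target slice. The corrections of those three depend only on later blocks. The map from base to changed polynomials is thus a triangular bijection, and it preserves the uniform distribution.
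\end{proof}

\section{Moving Values along Unknown Pointers}\label{sec:transport}

We now meet a regular request of rank $s$ on $\sigma_T$ in stage $s$. Fix a suffix after the stage for which the request is given by $\psi=\psi_2\circ\psi_1$, $b$, $\cA$, $\pos$ and $\kappa$. We consider the slices with this suffix that are on target before the first transport level, and we identify copies. Such a slice is described by its transport coordinates, which we renumber as $y_1,\dots,y_T$.

A slice, pool or token has \emph{height} $i$ if $y_j=\hat y_j$ for $j\le i$ and $y_j\ne\hat y_j$ for $j>i$. At transport level $i$, the line through a slice of height $i$ contains $d-1$ further slices, all of height $i-1$. These are the only lines we treat specially. All other lines are sampled as in the natural planting and are never changed.

The \emph{roots} are the tokens of height $T$ at the positions $\pos(v,a)$. We will serve each root by a tree of new groups. The reduction does not know where these groups will lie, so every pool must keep a token available for them, and it must do so invisibly.

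\subsection{Keeping a spare token}

Let $\cW$ be the law of a uniformly random subset of $[M]$ whose size is Poisson with mean $\bar m$, capped at $M$. Put $\eta=1/(2d)$.

\begin{lemma}\label{lem:spare}
Let $\Phi\subseteq[M]$ with $|\Phi|\ge M/(2d)$. Let $\cW_\Phi$ be the law of $W\setminus\{\iota\}$, where $W\sim\cW$ and $\iota\in\Phi$ is uniform and independent of $W$. There is a distribution $\cR_\Phi$ such that $(1-\eta)\cW_\Phi+\eta\cR_\Phi$ is within negligible statistical distance of $\cW$.
\end{lemma}

\begin{proof}
Call $V\subseteq[M]$ \emph{typical} if $\bigl||V|-\bar m\bigr|\le d^6$ and $|\Phi\setminus V|\le|\Phi|/d+d^6$. Since $M=d^{10}$ and $d\ge\log N$, Chernoff bounds show that atypical sets have negligible probability under both $\cW$ and $\cW_\Phi$.

For typical $V$ and $\iota\notin V$ we have $\cW(V\cup\{\iota\})/\cW(V)=\bar m/(M-|V|)$. Using $M-\bar m=d^9$ and $|\Phi|\ge d^9/2$, we get
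\[
 \frac{\cW_\Phi(V)}{\cW(V)}
 =\frac{|\Phi\setminus V|}{|\Phi|}\Bigl(1+\frac{\bar m}{M-|V|}\Bigr)
 \le1+O(d^{-2})\le\frac1{1-\eta}.
\]
So the negative part of $\cW-(1-\eta)\cW_\Phi$ has negligible mass. Take $\cR_\Phi$ proportional to the positive part.
\end{proof}

\subsection{The base planting}

Each pool of height less than $T$ draws three things from $F_s$:
\begin{itemize}
\item a uniformly random \emph{spare} token $\iota$;
\item a \emph{flag}, which is \emph{good} with probability $1-\eta$;
\item a \emph{coin}, which is heads with probability $1-1/d$.
\end{itemize}
A pool containing a root has the root as its spare, is good, and draws a coin. The other pools of height $T$ have no spare.

We sample levels $i=T,\dots,1$ in this order. Each pool of height $i$ chooses a set $V$ of its tokens.
\begin{itemize}
\item If it has no spare, then $V\sim\cW$.
\item If it is good, it samples $W\sim\cW$ conditioned on $\iota\in W$ when the coin is heads, and on $\iota\notin W$ otherwise. Then $V=W\setminus\{\iota\}$.
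\item If it is not good, then $V\sim\cR_\Phi$, where $\Phi$ is its set of strays at level $i+1$.
\end{itemize}
Each token of $V$ starts a group with a uniformly random label through its pool. Each pool of height $i-1$ assigns the groups through it to distinct uniformly random tokens other than its spare. Groups get uniform polynomials, and strays draw theirs from $F_s$.

Thus the spare of a good pool of height $i$ is a base stray at transport levels $i$ and $i+1$, whenever these exist. The base planting does not depend on the input.

\subsection{The changes}

We define \emph{active} tokens. An active token of height $i$ is the spare of a good pool and carries a request on $\sigma_i$. The roots are active, with their given requests.

Let $\tau$ be active, with height $i\ge1$, request $\Delta\in\F^{B-i}$, and base polynomial $\bar z$ at level $i$. Define $z$ by
\[
 z^+=\bar z^++\Delta,\qquad z(\hat y_i)=\bar z(\hat y_i).
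\]
If the coin of its pool is tails, then $\tau$ remains a stray and gets polynomial $z$.

If the coin is heads, then $\tau$ tries $\lceil\log^2N\rceil$ \emph{candidate} labels through its pool, and chooses the first whose other $d-1$ pools are all good. A new group with this label and polynomial $z$ is formed from $\tau$ and the spares of those pools. Each such spare becomes active. If it has coordinate $y_i$ and base polynomial $z'$ at level $i$, its request on $\sigma_{i-1}$ is
\begin{equation}\label{eq:mate}
 \bigl((z+z')^+,\ (z+z')(y_i)\bigr).
\end{equation}

It remains to define the candidates. Suppose $\tau$ descends from the root at $\pos(v,a)$, and put $u=\psi_1(v)$. Let $k_T,\dots,k_{i+1}$ be the numbers of the candidates chosen on the way to $\tau$. Candidate $k$ has the place of $\tau$ on the image of $f_{i,\hat y_i}$. Its other $w$ bits are drawn from $F_s$ under the name
\[
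 (u,\ a,\ i,\ y_{i+1},\dots,y_T,\ k_{i+1},\dots,k_T,\ k).
\]
The name contains $u$ rather than $v$, which is the point of the construction.

Indeed, fix a slice $y$ of height $0$. Each bit of the place of an active token in this slice is copied either from the root's place or from a string drawn under one of these names. The bits copied from the root form the set $J_0$ of Lemma~\ref{lem:design}(b), with $t_i=y_i$ and $t'_i=\hat y_i$. So the place is determined by $u$ and by
\[
 a'=(a,\ k_1,\dots,k_T,\ e),\qquad e\in\{0,1\}^{J_0}.
\]
For every such pair, let $\site(u,a')$ be the position of the spare at the resulting place. This function does not depend on the input and has a circuit of depth $O(\delta)$. There are at most $|\cA|d^Td^5\le d^{6T(H-s+1)}$ indices $a'$. Over all stages and suffixes there are at most $N^2$ sites and at most $N^2$ active tokens.

The stage \emph{fails} if some search finds no label, if two new groups of one level meet the same pool, or if two sites in one slice have the same place. It also fails if the base sampling is impossible because a pool has too few free tokens.

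\begin{lemma}\label{lem:route}
Suppose the stage does not fail, and $\sigma_0$ changes by the requests of the active tokens of height $0$. Then $\sigma_T$ meets its request and the masks of the transport levels do not change. The request on $\sigma_0$ satisfies the hypotheses of Lemma~\ref{lem:circuit}.
\end{lemma}

\begin{proof}
An active token of height $i$ keeps its check at level $i$ and its vector $\sigma_{i-1}$, while $\sigma_i$ changes by its request. For any other member of its new group, \eqref{eq:mate} changes the link at level $i$ by the same amount as the check. It also cancels the change of the value, so $\sigma_i$ is unchanged. This proves the first statement.

The circuit at $\site(u,a')$ receives $v=\psi_1^{-1}(u)$ and $\psi(v)=\psi_2(u)$. It computes $\pos(v,a)$ and the root's request $\kappa(v,a)\psi(v)_b$. It then follows the branch given by its slice. For $i=T,\dots,1$, it draws the coin and the base polynomial, tests all candidates in parallel, moves to the member with coordinate $y_i$, and evaluates \eqref{eq:mate}. Each step has depth $O(\delta)$.

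The circuit outputs the resulting request if all coins were heads and the chosen numbers and the bits in $J_0$ agree with $a'$. Otherwise it outputs zero. Its total depth is $O(\delta^2)$.
\end{proof}

\subsection{The changed planting is natural}

\begin{lemma}\label{lem:natural}
Fix the roots and their requests for all suffixes, and replace $F_s$ by a uniformly random function. Up to statistical distance $N^{-1/2}$, the stage does not fail and its changed transport levels are distributed as in the natural planting.
\end{lemma}

\begin{proof}
Each label passes through exactly one pool with $y_i=\hat y_i$. So a line of level $i$ in the natural planting can be generated as follows. Each such pool independently picks a set of \emph{served} tokens from $\cW$. Each served token starts a group with a uniform label through its pool. The other pools assign these groups uniformly.

We show for $i=T,\dots,1$ that, given the changed groups above level $i$, level $i$ is generated in this way up to a small error. Negligible events are absorbed into that error. Our induction hypothesis is:
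\begin{itemize}
\item[$(*)$] Given the changed groups above level $i$, the served sets of the pools of height $i$ are independent samples from $\cW$.
\end{itemize}
It holds for $i=T$. The served set of a root's pool is $W$ itself, and the probability of heads equals $\Pr[\iota\in W]$ up to a negligible error.

\paragraph{Labels.}
The labels of base groups are uniform. Let $P$ be the pool of an active token of height $i$ whose coin is heads. Let $Z_P$ be the fraction of labels through $P$ whose other pools are all good. Nothing considered so far depends on the flags of height $i-1$, so
\[
 \mathbf E Z_P=\gamma:=(1-\eta)^{d-1}\ge1/2 .
\]
By \eqref{eq:spread}, two independent labels through $P$ share another pool with probability at most $dN^{-9}$. This bounds the variance of $Z_P$. By Chebyshev's inequality and a union bound, all these pools satisfy $|Z_P-\gamma|\le N^{-3}$, except with probability $d/N$.

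Fix flags for which this holds. Distinct active tokens use independent fresh candidates, because $v\mapsto u$ is a bijection. So all searches succeed except with negligible probability, and they choose independent labels, each uniform among those with good pools. By \eqref{eq:spread}, two new groups meet in a pool with probability $O(N^4\cdot dN^{-9})$.

An outcome of flags and labels with no such meeting has probability
\[
 (1-N^{-\omega(1)})\Pr[\text{flags}]\prod_P\frac{2^{-w}}{Z_P}
 =\bigl(1\pm O(1/N)\bigr)\Pr[\text{flags}]\prod_P\frac{2^{-w}}{\gamma}.
\]
The last product, times $\Pr[\text{flags}]$, is its probability in a simpler experiment: choose the new labels uniformly and independently, make their pools good, and draw all other flags independently. At a cost of $O(d/N)$ we switch to this experiment. Now every served token has an independent uniform label.

\paragraph{Assignments.}
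The spares of height $i-1$ are uniform and independent of the flags and labels. A pool on a new group gives that group its spare, and assigns its other groups uniformly to the remaining tokens. Any other pool assigns its groups uniformly while avoiding one uniformly random token. In both cases the assignment is uniform. So the groups of level $i$ have the natural distribution.

\paragraph{The next level.}
Suppose $i>1$, and condition on the groups of level $i$. A pool of height $i-1$ that lies on a new group is good, and its served set at level $i-1$ is $W\sim\cW$. In any other pool, the spare is uniform among the strays $\Phi$ at level $i$, and the flag is fresh. By Lemma~\ref{lem:spare}, its served set has law $\cW$ up to a negligible error. These pools are independent, which gives $(*)$ for $i-1$.

\paragraph{Polynomials and sites.}
The groups do not depend on the polynomials. The polynomial chosen by an active token at level $i$ is its own uniform base polynomial plus a function of the fixed requests and of base polynomials at higher levels. So all polynomials in the changed planting are independent and uniform.

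Finally, consider two sites in one slice. If they have the same $(u,a,k_1,\dots,k_T)$, their places differ in $J_0$. Otherwise they take at least $w/3$ bits from independent strings at level $1$, and have the same place with probability at most $N^{-9}$.

The errors add up to $O(Td/N)\le N^{-1/2}$.
\end{proof}

\section{The Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose an efficient algorithm $\mathsf A$ computes a $(\log^cn)$-approximate cover with local space $O(n^{1/60})$ in $R=o(\log n/(\log\log n)^C)$ rounds. On our instances, $R=o(H)$ and $n^{1/60}\le N^{11/12}$. Fix $v_0\in[N]$ and a bit index $b$. We first show how to compute $\beta=\Theta(v_0)_b$.

\paragraph{Construction.}
Choose $\hat y$, a position $(p_0,\iota_0)$ and $\kappa_0\in\F$ uniformly at random. Identify $[N]$ with a subset of $\{0,1\}^w$. In each line of the final level that is on target, add $\kappa_0\Theta(v)_b$ to the polynomial at position $(p_0\oplus v,\iota_0)$, for every $v\in[N]$. The final checks then meet a regular request of rank $H$.

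For $s=H,\dots,1$, apply Section~\ref{sec:transport} and then Lemma~\ref{lem:circuit}. This leaves a regular request of rank $0$ on the link of the first level. We drop it, so that it changes the masks of that level.

Let $\mu$ consist of the base masks plus all dropped requests. If no stage fails, $\mu$ is the family of masks of the changed planting. Only the masks of the first level depend on the input. For fixed random choices, each of them depends on at most one bit of some $\theta_j(u)$ or $\theta_j^{-1}(u)$, with $j$ and $u$ fixed in advance.

Let $G$ be the final group at position $(p_0\oplus v_0,\iota_0)$ in an on-target line with uniformly random merge coordinates. Let $\bar z$ be its base polynomial, which is a constant known to the reduction. We run $\mathsf A$ on $I(\mu)$, and answer $0$ exactly when the cover contains $(G,\bar z)$. Note that $\bar z=z_G+\kappa_0\beta$, where $z_G$ is the polynomial of $G$ in the changed planting.

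\paragraph{Correctness.}
Fix the input. For $0\le e\le H+1$, define an experiment $E_e$. It takes epochs $0,\dots,e-1$ from an independent natural planting, and the later epochs from the construction. It runs $\mathsf A$ on the instance given by the masks of this planting. It \emph{succeeds} if no stage in the later epochs fails, and the test for $(G,z_G+\kappa_0\beta)$ gives the answer $\beta$. When $E_0$ succeeds, the reduction is correct.

In $E_{H+1}$ the planting is natural and independent of $(G,\kappa_0)$, and $G$ is a uniformly random final group. If $\beta=0$, the tested set is a uniformly random planted final set. If $\beta=1$, it is a uniformly random final set. By Lemma~\ref{lem:sound}, this experiment succeeds with probability $1-o(1)$.

Now compare $E_e$ with $E_{e+1}$. Circuits containing $F_e$ are evaluated only by blocks in epochs $e-1$ and $e-2$, and $E_e$ has replaced those epochs. Later epochs do not depend on $F_e$. So $E_e$ can be run with oracle access to $F_e$.

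With the input hard-wired, this takes a circuit of size $2^{O(M)}\poly(N)\le2^{\lambda^\varepsilon}$. Here we use that $\mathsf A$ is efficient, and we sample from $\cW$ and $\cR_\Phi$ by tables, with negligible error. By Assumption~\ref{ass:prf}, replacing $F_e$ with a random function changes the success probability negligibly.

After this replacement, the blocks of epoch $e$ are natural and independent of the later epochs, by Lemma~\ref{lem:circuit}. For $e=H$ the same is immediate for the final level. The transport levels of epoch $e$ read the function at different inputs. By Lemma~\ref{lem:natural}, given the blocks and the later epochs, they are within distance $N^{-1/2}$ of natural.

So the success probabilities of $E_e$ and $E_{e+1}$ differ by $O(N^{-1/2})$. Summing over $e$, the reduction is correct with probability $1-o(1)$ on every input.

\paragraph{Implementation in \MPC.}
Take the majority of $\poly(N)$ independent repetitions. By a union bound over all inputs, some fixed choice of all the randomness, including that of $\mathsf A$, is correct on every input. We hard-wire this choice.

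After inverting the $\theta_j$ by sorting, each element--set incidence is a fixed function of one bit at a fixed address. So all the instances are built in $O(1)$ rounds. We run $\mathsf A$ on them in parallel, for all $v_0$ and $b$. This solves composition deterministically in $R+O(1)=o(H)$ rounds with local space $O(N^{11/12})$. By Lemma~\ref{lem:comp}, this contradicts the connectivity conjecture.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ds}]
Given a set cover instance, take its incidence graph and add a hub adjacent to all sets. A cover together with the hub is a connected dominating set. Conversely, a dominating set gives a cover that is no larger: remove the hub, and replace each element by a set containing it.

For fractional set cover, given a solution $x$, pick each set $S$ with probability $\min\{1,3x_S\ln n\}$. With probability $1-o(1)$ this is a cover of size $O(\log n)\sum_Sx_S$.

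Both reductions are efficient and take $O(1)$ rounds, so Theorem~\ref{thm:main} applies with $c+2$ in place of $c$.
\end{proof}

\section{Conclusions}

Under the connectivity conjecture and a standard cryptographic assumption, approximate set cover and dominating set need nearly logarithmic time in scalable \MPC, whether or not the algorithm is component-stable. The logarithmic loss in lifting from \LOCAL{} therefore does not describe the true complexity of all local problems.

Several questions remain. Can the pseudorandom functions be removed, so that the bound covers unbounded local computation? Does it hold for every $\phi<1$? Can the gap to the $\tilde O(\log^{3/2}n)$ algorithm of \cite{DDLM24} be closed? Finally, our elements lie in polynomially many sets, and the transport levels rely on this. Whether the connectivity conjecture implies a polylogarithmic bound for vertex cover or matching is open.

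\begin{thebibliography}{DDLM24}

\bibitem[AK18]{AK18} S.~Assadi and S.~Khanna. Tight bounds on the round complexity of the distributed maximum coverage problem. \emph{SODA}, 2018. arXiv:1801.02793.

\bibitem[Bea91]{Bea91} D.~Beaver. Efficient multiparty protocols using circuit randomization. \emph{CRYPTO}, 1991.

\bibitem[BPR12]{BPR12} A.~Banerjee, C.~Peikert and A.~Rosen. Pseudorandom functions and lattices. \emph{EUROCRYPT}, 2012.

\bibitem[CDMV26]{CDMV26} K.~Cho, M.~Dory, Y.~Maus and T.~de Vos. Deterministic distance approximation in MPC via improved hitting sets. arXiv:2606.03674, 2026.

\bibitem[CDP21]{CDP21} A.~Czumaj, P.~Davies and M.~Parter. Component stability in low-space massively parallel computation. \emph{PODC}, 2021. arXiv:2106.01880.

\bibitem[CHS20]{CHS20} K.-M.~Chung, K.-Y.~Ho and X.~Sun. On the hardness of massively parallel computation. \emph{SPAA}, 2020. arXiv:2008.06554.

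\bibitem[CW16]{CW16} A.~Chakrabarti and A.~Wirth. Incidence geometries and the pass complexity of semi-streaming set cover. \emph{SODA}, 2016.

\bibitem[DDLM24]{DDLM24} L.~Dhulipala, M.~Dinitz, J.~{\L}\k{a}cki and S.~Mitrovi\'c. Parallel set cover and hypergraph matching via uniform random sampling. \emph{DISC}, 2024. arXiv:2408.13362.

\bibitem[GKU19]{GKU19} M.~Ghaffari, F.~Kuhn and J.~Uitto. Conditional hardness results for massively parallel computation from distributed lower bounds. \emph{FOCS}, 2019.

\bibitem[GSZ11]{GSZ11} M.~Goodrich, N.~Sitchinava and Q.~Zhang. Sorting, searching, and simulation in the MapReduce framework. \emph{ISAAC}, 2011.

\bibitem[GU19]{GU19} M.~Ghaffari and J.~Uitto. Sparsifying distributed algorithms with ramifications in massively parallel computation and centralized local computation. \emph{SODA}, 2019.

\bibitem[KMW06]{KMW06} F.~Kuhn, T.~Moscibroda and R.~Wattenhofer. The price of being near-sighted. \emph{SODA}, 2006.

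\bibitem[KSV10]{KSV10} H.~Karloff, S.~Suri and S.~Vassilvitskii. A model of computation for MapReduce. \emph{SODA}, 2010.

\bibitem[NR04]{NR04} M.~Naor and O.~Reingold. Number-theoretic constructions of efficient pseudo-random functions. \emph{Journal of the ACM}, 51(2), 2004.

\bibitem[NS22]{NS22} D.~Nanongkai and M.~Scquizzato. Equivalence classes and conditional hardness in massively parallel computations. \emph{Distributed Computing}, 35, 2022.

\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{Journal of Computer and System Sciences}, 49(2), 1994.

\bibitem[RVW18]{RVW18} T.~Roughgarden, S.~Vassilvitskii and J.~Wang. Shuffles and circuits (on lower bounds for modern parallel computation). \emph{Journal of the ACM}, 65(6), 2018.

\bibitem[Sha79]{Sha79} A.~Shamir. How to share a secret. \emph{Communications of the ACM}, 22(11), 1979.

\end{thebibliography}

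\end{document}
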